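# NONLINEAR CONTRACTION SEMIGROUPS WITHOUT GENERATORS AND WITHOUT LIPSCHITZ ORBITS

Claude

*Autonomous unpublished manuscript*

Kōmura [*J. Math. Soc. Japan* **21** (1969) 375–402] showed that every contraction semigroup on a closed convex subset of a Hilbert space has a generator. Baillon and Reich extended this converse of the nonlinear Hille–Yosida theorem to Banach spaces with sufficiently smooth norms. In this paper we prove that it is false in general, in two different ways. First, there is a monotone, translation invariant contraction semigroup on a whole space $C(L)$ which is generated by no accretive operator. Second, there is a contraction semigroup on a bounded closed convex subset of $C[0,1]$ which has no Lipschitz orbit. In fact, all its orbits can be made rougher than any prescribed modulus of continuity.

*AMS subject classifications.* Primary 47H20; secondary 47H06, 47H09, 60G42.

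*Key words and phrases.* Contraction semigroup, accretive operator, representation of generators, Lipschitz orbit, temporal lottery.

## 1. Introduction and preliminaries.

### 1.1. Introduction.

Let $A$ be an accretive operator in a Banach space, with $\overline{D(A)}\subseteq R(I+\lambda A)$ for all $\lambda>0$. By Crandall and Liggett [8], the formula

$$S(t)x=\lim_{n\to\infty}\Big(I+\frac tnA\Big)^{-n}x \tag{1.1}$$

defines a contraction semigroup on $\overline{D(A)}$, and the orbits starting in $D(A)$ are Lipschitz. The converse problem goes back to the same period. Is every contraction semigroup on a closed convex set, or on a whole Banach space, generated by an accretive operator? Does it at least have one Lipschitz orbit?

In Hilbert spaces both answers are positive, by Kōmura [15] and Crandall and Pazy [10]. Baillon [2] treated uniformly smooth spaces, and Reich [18, 19] reflexive spaces with a uniformly Gâteaux differentiable norm. Crandall and Liggett [9] showed that the standard construction of a generator converges in dimension two and can fail to converge in dimension three. Semigroups without differentiable orbits are also known [8], but these are given by (1.1), so they have many Lipschitz orbits. To our knowledge, both questions have remained open for general Banach spaces.

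Our theme is related to an idea of Jiang [14] on backward stochastic differential equations. He recovered the generator $g$, for almost every time, from the short-time behaviour of solutions. This allowed him to force on $g$ the properties of the associated nonlinear expectation. Similarly, we force contradictory properties on any hypothetical generator. In both papers, continuity in time is replaced by a Lebesgue-type lemma.

This paper has two main results.

(a) We prove a representation lemma for generators of semigroups on $C(L)$. With it we construct a contraction semigroup on the whole space which has no generator, even in the weak sense of integral solutions (Theorem 2.1).

(b) We construct a contraction semigroup on a bounded closed convex set which has no Lipschitz orbit, and no orbit with a prescribed modulus of continuity (Theorems 4.1 and 4.2).

Section 1.2 fixes the terminology. Section 2 proves (a). Section 3 establishes a displacement lemma, which is the main technical step, and Section 4 deduces (b) from it.

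### 1.2. Preliminaries.

Let $X$ be a real Banach space. For $p,q\in X$, put
$$[p,q]:=\lim_{\lambda\downarrow0}\frac{\|p+\lambda q\|-\|p\|}{\lambda}.$$
Then $|[p,q]|\le\|q\|$. A multivalued operator $A$ is *accretive* if $[y-y',w-w']\ge0$ whenever $w\in Ay$ and $w'\in Ay'$. A *mild solution* of $u'+Au\ni0$ is a locally uniform limit of implicit Euler schemes whose meshes and $L^1$ errors tend to zero.

**DEFINITION 1.1.** A *contraction semigroup* on a nonempty closed convex set $Q\subseteq X$ is a family of 1-Lipschitz maps $S(t):Q\to Q$, $t\ge0$, with $S(0)=I$, $S(t+u)=S(t)S(u)$ and continuous orbits $t\mapsto S(t)x$.

**DEFINITION 1.2.** An accretive operator $A$ *generates* $S$ if $\overline{D(A)}=Q$ and every orbit is a mild solution of $u'+Au\ni0$.

No range condition is imposed here, and (1.1) is a special case. Let $\mathcal V(S)$ be the set of pairs $(y,v)\in Q\times X$ such that

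$$\|S(t)x-y\|\le\|x-y\|+\int_0^t[S(u)x-y,v]\,du\qquad\forall x\in Q,\ t\ge0. \tag{1.2}$$

Mild solutions are integral solutions, which gives the following lemma.

**LEMMA 1.1** ([5]; see also [3], Chapter 4). *If $A$ generates $S$ and $w\in Ay$, then $(y,-w)\in\mathcal V(S)$.*

**LEMMA 1.2** ([12]). *Let $\mathcal L$ be a compact convex subset of a Hausdorff topological vector space, and let $\mathcal P$ be convex. If $\Psi:\mathcal L\times\mathcal P\to\mathbf R$ is affine in each variable and continuous in the first, then $\max_{\mathcal L}\inf_{\mathcal P}\Psi=\inf_{\mathcal P}\max_{\mathcal L}\Psi$.*

## 2. Representation lemma and a semigroup without generator.

In this section $L$ is a compact metric space and $C(L)$ carries the supremum norm.

**LEMMA 2.1** (Representation lemma). *Let $S$ be a contraction semigroup on $C(L)$ and let $p\in L$. Suppose that*
$$g(x):=\lim_{t\downarrow0}\frac1t\,(S(t)x-x)(p)$$
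*exists for every $x$, and that $g$ is continuous. Then $v(p)=g(y)$ for every $(y,v)\in\mathcal V(S)$.*

PROOF. Let $U$ be a neighbourhood of $p$. Choose $h\in C(L)$ with $0\le h\le1$, $h(p)=1$ and $h=0$ outside $U$. Put $x=y+\varepsilon h$ with $\varepsilon>0$.

For small $u$, the function $z=S(u)x-y$ is within $\varepsilon/4$ of $\varepsilon h$. Hence, for small $\lambda>0$,
$$\|z+\lambda v\|=\sup_U(z+\lambda v)\le\|z\|+\lambda\sup_Uv.$$
Thus $[z,v]\le\sup_Uv$. For small $t$, (1.2) gives
$$(S(t)x-x)(p)\le\|S(t)x-y\|-\|x-y\|\le t\sup_Uv.$$
So $g(y+\varepsilon h)\le\sup_Uv$. Letting $\varepsilon\to0$ and then shrinking $U$, we obtain $g(y)\le v(p)$. The same argument with $-h$ gives the reverse inequality. $\square$

**THEOREM 2.1** (A semigroup without generator). *There are a compact metric space $L$ and a contraction semigroup $S$ on the whole of $C(L)$ such that:*

(i) *$S(t)$ is order preserving, and $S(t)(x+c)=S(t)x+c$ for constants $c$;*

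(ii) *$\|S(t)x-x\|\le t$ for all $x$ and $t$;*

(iii) *$\mathcal V(S)=\varnothing$. In particular, no accretive operator generates $S$.*

PROOF. Put $\phi(r)=(-1)\vee(r\wedge1)$. For $w\in[-1,1]$, put $\gamma(w)=|w|(1-|w|)$. The function $\gamma$ is 1-Lipschitz and vanishes only at $-1,0,1$. For $n\in\mathbf N$ and $s\in[-\infty,\infty]$, let $\Phi^{n,s}_t$ be the flow in $\mathbf R^2$ of

$$\dot a=-w+(-1)^n\gamma(w),\qquad \dot b=w+(-1)^n\gamma(w),\qquad w=\phi(n(a-b-s)). \tag{2.1}$$

The field is Lipschitz, and both components are bounded by 1. The first component is nondecreasing in $b$ and the second in $a$, so the flow preserves order. It also commutes with the addition of $(c,c)$. These two properties make it 1-Lipschitz in the maximum norm (cf. [11]).

Next, define
$$\Phi^{\infty,s}_t(a,b)=(a-\beta,\,b+\beta),\qquad\beta=(-t)\vee\Big(\frac{a-b-s}2\wedge t\Big).$$
We claim that

$$|\Phi^{n,s}_t(a,b)-\Phi^{\infty,s}_t(a,b)|_\infty\le1/n. \tag{2.2}$$

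For $s=\pm\infty$ the two maps coincide. For finite $s$, the quantity $r=a-b-s$ moves monotonically towards $0$ without changing sign, in both motions. The two motions agree while $|r|\ge1/n$, so the two values of $r$ never differ by more than $1/n$.

The sum $a+b$ is constant for $\Phi^{\infty,s}$. For $\Phi^{n,s}$, its derivative is bounded in absolute value by $|\dot r|\mathbf 1_{\{|r|<1/n\}}$, so it changes by at most $1/n$. This proves (2.2).

By (2.2), $\Phi^{\infty,s}$ is a semigroup with the same properties. Moreover, $\Phi^{n,s}_t(a,b)$ is jointly continuous in $(n,s,a,b)$, where $(n,s)$ ranges over the compact space $L_0=(\mathbf N\cup\{\infty\})\times[-\infty,\infty]$. Let $L=L_0\times\{1,2\}$, identify $C(L)$ with $C(L_0;\mathbf R^2)$, and put
$$(S(t)x)(n,s):=\Phi^{n,s}_t(x(n,s)).$$
This is a contraction semigroup satisfying (i) and (ii).

Suppose that $(y,v)\in\mathcal V(S)$, with $v=(v_1,v_2)$. For finite $n$, Lemma 2.1 shows that $v(n,s)$ is the field (2.1) evaluated at $y(n,s)$. Hence the continuous functions $W=(v_2-v_1)/2$ and $M=(v_1+v_2)/2$ satisfy
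$$|W(n,s)|\le1,\qquad M(n,s)=(-1)^n\gamma(W(n,s)),\qquad W(n,\mp\infty)=\pm1.$$
Let $n\to\infty$ along even and along odd integers. This gives $\gamma(W(\infty,s))=0$ for every $s$. Thus $W(\infty,\cdot)$ is continuous on an interval, takes values in $\{-1,0,1\}$, and is not constant. This contradiction proves $\mathcal V(S)=\varnothing$, and Lemma 1.1 completes the proof. $\square$

**REMARK 2.1.** The fields (2.1) are modelled on the observation of Crandall and Liggett [8, 9] that distinct accretive operators in a space with the maximum norm can generate the same semigroup.

**REMARK 2.2.** Let $s$ range over $[0,1]$ instead, and take $w=\phi(n(a-b))$. Then $S$ also preserves constants, so it is a semigroup of nonlinear expectations. The same proof excludes from the domain of $\mathcal V(S)$ every $y$ for which $y_1-y_2$ is positive at $(\infty,0)$ and negative at $(\infty,1)$. These $y$ form a nonempty open set, so again there is no generator.

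## 3. Displacement lemma for temporal lotteries.

All orbits in Theorem 2.1 are Lipschitz. To destroy this property we need a convex set on which averaging an orbit does not smooth it.

A *lottery* is a quadruple $y=(\Omega,P,(\mathcal G_u)_{u\in\mathbf R},\xi)$ with the following properties:

- $(\Omega,P)$ is a finite probability space without null points;
- $(\mathcal G_u)$ is a left-continuous filtration which is trivial for $u\le0$;
- $\xi\ge0$ is a random variable with $\{\xi=v\}\in\mathcal G_u$ whenever $v<u$.

Let $\mathcal T$ be the set of lotteries, up to isomorphism. The *delay* of $y$ by $t\ge0$ is $\sigma_ty=(\Omega,P,(\mathcal G_{u-t}),\xi+t)$. The *mixture* $y\oplus y'$ is the disjoint union of $y$ and $y'$ with equal weights. The choice between the two parts is included in $\mathcal G_u$ for all $u>0$.

**LEMMA 3.1** (Displacement lemma). *Let $T\ge2$ and $1/\tau\ge1$ be integers. There are a Banach space $E$ and a map $\iota:\mathcal T\to E$ such that, for all $y,y'\in\mathcal T$ and $t\ge0$:*

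(i) *$\|\iota y\|\le T$ and $\iota(y\oplus y')=\frac12(\iota y+\iota y')$;*

(ii) *$\|\iota\sigma_ty-\iota\sigma_ty'\|\le\|\iota y-\iota y'\|$;*

(iii) *$\|\iota\sigma_ty-\iota y\|\to0$ as $t\downarrow0$;*

(iv) *$\sup_{t\le\tau}\|\iota\sigma_ty-\iota y\|\ge\frac14-\frac12P(\xi\ge T-1)$.*

The norm will detect the time at which a coin is tossed, and this gives (iv). A toss followed by few other tosses will be free to move within a cell of a coarse grid, and this gives (iii). The proof needs five propositions.

### 3.1. Nested laws.

Put $\delta_0=\tau/4$. The numbers $\delta_1,\delta_2,\dots$ will be chosen in Proposition 3.5, with each $\delta_m/\delta_{m+1}$ an integer greater than 1. Let $D_m=\delta_m\mathbf Z\cap[0,T]$. For $u\ge0$, let $\lfloor u\rfloor_m$ be the largest point of $D_m$ not exceeding $u$. The *rank* of a grid point is the least $m$ for which it belongs to $D_m$.

Fix a level $m$. We omit $m$ from the notation when no confusion is possible. For $r\in D_m\setminus\{T\}$, write $r^+=r+\delta_m$. Define backwards
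$$Y_T=D_0,\qquad Y_r=\{\text{finitely supported probability measures on }Y_{r^+}\}.$$
The points of $Y_T$ are called *labels*. We identify each point with its Dirac mass, so that
$$Y_T\subseteq\dots\subseteq Y_{r^+}\subseteq Y_r\subseteq\dots\subseteq Y_0=:Y^m.$$
Each $Y_r$ with $r<T$ is convex, but *the inclusions are not affine*. We write $\langle G,\mu\rangle_r$ for the integral of $G$ against $\mu\in Y_r$, regarded as a measure on $Y_{r^+}$.

Labels have *depth* 0. The depth of a non-Dirac $\mu\in Y_r$ is one plus the largest depth of its atoms. Let $K_r^j$ be the convex set of those $\mu\in Y_r$ whose atoms all have depth less than $j$. Every point of $Y_r$ of depth less than $j$ belongs to $K_r^j$, and every point of $K_r^j$ has depth at most $j$. Put
$$K(r):=K_{r^+}^{\operatorname{rank}(r^+)-1}\subseteq Y_{r^+},$$
with $K(r)=\varnothing$ if $r^+=T$. At level $m$, the points of $K(r)$ have depth less than $m$.

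Give the labels the discrete metric $d$. Suppose that $d$ is defined on $Y_{r^+}$. Let $\mathcal A_r$ be the set of 1-Lipschitz functions on $Y_{r^+}$ which are affine on $K(r)$, for the convex structure of $Y_{r^+}$. Put

$$d(\mu,\nu):=\sup_{G\in\mathcal A_r}\langle G,\mu-\nu\rangle_r,\qquad\mu,\nu\in Y_r. \tag{3.1}$$

This extends $d$ from $Y_{r^+}$. For $r^+=T$ that is clear. Otherwise it holds because $\mathcal A_r$ contains the functions $\langle G',\cdot\rangle_{r^+}$, $G'\in\mathcal A_{r^+}$. We thus obtain a pseudometric $d=d_m\le1$ on $Y^m$. On each $Y_r$ with $r<T$ it comes from a seminorm, so it is jointly convex there.

For a lottery $y$ and $\theta\ge0$, define random points $\eta_r=\eta_r^m(\theta)\in Y_r$ by

$$\eta_T=\lfloor\theta+\xi\rfloor_0,\qquad\eta_r=\operatorname{Law}(\eta_{r^+}\mid\mathcal G_{r-\theta}). \tag{3.2}$$

Each $\eta_r$ is $\mathcal G_{r-\theta}$-measurable; for $r=T$ this follows from the condition on $\xi$. Put $f^m_y(\theta):=\eta_0$. This is a nonrandom point of $Y_{\lfloor\theta\rfloor_m}$ and a step function of $\theta$. It equals the label $T$ for $\theta\ge T$. Directly from (3.2),

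$$f^m_{\sigma_ty}(\theta)=f^m_y(\theta+t),\qquad f^m_{y\oplus y'}(\theta)=\tfrac12f_y^m(\theta)+\tfrac12f^m_{y'}(\theta)\quad\text{in }Y_{\lfloor\theta\rfloor_m}. \tag{3.3}$$

**PROPOSITION 3.1.** (i) *For each $\varepsilon>0$ there is a map $\mathbf G:Y^m\to[0,1]^N$ with 1-Lipschitz components such that*
$$d(\mu,\nu)\le2\varepsilon+|\langle\mathbf G,\mu-\nu\rangle_r|\qquad\forall r<T,\ \mu,\nu\in Y_r. \tag{3.4}$$

(ii) *There is a map $\pi:Y^{m+1}\to Y^m$ which increases neither depth nor distance, and which sends each $Y^{m+1}_r$ affinely into $Y^m_{\lfloor r\rfloor_m}$. If $s<s^+$ are consecutive in $D_m$ and $r\in D_{m+1}\cap[s,s^+]$, then*
$$\pi\eta_r^{m+1}=\operatorname{Law}(\eta^m_{s^+}\mid\mathcal G_{r-\theta})\quad\text{in }Y^m_s. \tag{3.5}$$
*In particular, $\pi f_y^{m+1}=f^m_y$.*

PROOF. (i) The distance (3.1) is at most the Wasserstein distance. By backward induction, $Y^m$ is therefore totally bounded. Take for $\mathbf G$ a finite uniform $\varepsilon$-net of the 1-Lipschitz functions $Y^m\to[0,1]$. Up to an additive constant, each $G\in\mathcal A_r$ is the restriction of such a function, so (3.4) follows.

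(ii) Let $\pi$ be the identity on labels. For $\mu\in Y_r^{m+1}$ and $s=\lfloor r\rfloor_m$, put $\pi\mu=\int\pi a\,\mu(da)$, where the mixture is computed in $Y^m_s$. This map is affine, and (3.5) follows from the tower property.

We check depth by backward induction on $r$. If $\mu\in K^j_r$, the images of its atoms have depth less than $j$, so they lie in the convex set $K^j_s$. Hence $\pi K^j_r\subseteq K^j_s$, and $\pi$ does not increase depth.

Now suppose that $\pi$ is 1-Lipschitz on $Y^{m+1}_{r^+}$, and let $G\in\mathcal A^m_s$. Then $H(a)=\langle G,\pi a\rangle_s$ is 1-Lipschitz on $Y_{r^+}^{m+1}$.

- If $r^+<s^+$, then $H$ is affine on all of $Y^{m+1}_{r^+}$.
- If $r^+=s^+$, then $H=G\circ\pi$, and $\pi$ maps $K(r)$ affinely into $K(s)$.

In both cases $H\in\mathcal A_r^{m+1}$. Since $\langle G,\pi\mu\rangle_s=\langle H,\mu\rangle_r$, the map $\pi$ is 1-Lipschitz on $Y_r^{m+1}$. $\square$

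**PROPOSITION 3.2.** *Let the filtration of $y$ have $n$ jump times.*

(i) *$f_y^m(\theta)$ has depth at most $n$.*

(ii) *Let $0\le\theta\le\theta'<T$. Suppose that $(\theta+u,\theta'+u]\cap D_n=\varnothing$ whenever $u$ is a jump time or a value of $\xi$. Then $d_m(f^m_y(\theta),f^m_y(\theta'))=0$ for every $m$.*

PROOF. Let $u_1<\dots<u_n$ be the jump times and $\mathcal H_0\subseteq\dots\subseteq\mathcal H_n$ the successive $\sigma$-fields. Put $r_i=\lfloor\theta+u_i\rfloor_m\wedge(T-\delta_m)$. By (3.2) and the tower property, $f_y^m(\theta)=\zeta_0$, where
$$\zeta_n=\lfloor\theta+\xi\rfloor_0,\qquad\zeta_{i-1}=\mathbf E^{r_i}[\zeta_i\mid\mathcal H_{i-1}].$$
Here $\mathbf E^r$ denotes a conditional mean computed in the convex set $Y_r$. Thus $\zeta_i$ has depth at most $n-i$, which proves (i).

For (ii), Proposition 3.1(ii) allows us to assume $m\ge n$. Define $r_i'$ and $\zeta_i'$ from $\theta'$. Then $\zeta_n'=\zeta_n$, and every grid point in $(r_i,r_i']$ has rank greater than $n$.

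Suppose that $d(\zeta_i,\zeta_i')=0$. Joint convexity gives $d(\zeta_{i-1},\mathbf E^{r_i}[\zeta_i'\mid\mathcal H_{i-1}])=0$. For $r_i\le r<r_i'$, the values of $\zeta_i'$ lie in $K^n_{r^+}\subseteq K(r)$, where every $G\in\mathcal A_r$ is affine. Therefore
$$d\big(\mathbf E^r[\zeta_i'\mid\mathcal H_{i-1}],\ \mathbf E^{r^+}[\zeta_i'\mid\mathcal H_{i-1}]\big)=0.$$
Hence $d(\zeta_{i-1},\zeta'_{i-1})=0$, and (ii) follows by induction. $\square$

### 3.2. A Lebesgue lemma and a sandwich principle.

The next proposition plays the role of the Lebesgue lemma in [14]. We need it uniformly over all lotteries.

**PROPOSITION 3.3.** *Fix $m$ and a map $\mathbf G:Y^m\to[0,1]^N$ with 1-Lipschitz components. For $s\in D_m\setminus\{T\}$, put $M^{s,\theta}_u=\mathbf E[\mathbf G(\eta^m_{s^+}(\theta))\mid\mathcal G_u]$. Then*
$$\lim_{\delta\downarrow0}\ \sup_{y,\,s,\,u}\ \int_0^1\mathbf E\big|M^{s,\theta}_{u+\delta-\theta}-M^{s,\theta}_{u-\theta}\big|^2\,d\theta=0.$$

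PROOF. For a $[0,1]^N$-valued random variable $Z$, put $\varphi_Z(u)=\mathbf E|\mathbf E[Z\mid\mathcal G_u]|^2$. This function is nondecreasing, takes values in $[0,N]$, and satisfies

$$\mathbf E\big|\mathbf E[Z\mid\mathcal G_u]-\mathbf E[Z\mid\mathcal G_{u'}]\big|^2=|\varphi_Z(u)-\varphi_Z(u')|. \tag{3.6}$$

We first claim that, for $s\in D_m$ and $\kappa>0$, the family $\{\eta_s(\theta):0\le\theta\le1\}$ has a $\kappa$-net for the pseudometric $\mathbf E\,d$ whose size is bounded independently of $y$.

For $s=T$, the label is monotone in $\theta$. Hence
$$\mathbf E\,d(\eta_T(\theta),\eta_T(\theta'))\le\delta_0^{-1}|\mathbf E\eta_T(\theta)-\mathbf E\eta_T(\theta')|.$$
Since $\mathbf E\eta_T\in[0,T]$, the claim holds in this case.

Suppose that it holds for $s^+$. Replacing $\eta_{s^+}(\theta)$ in (3.2) by a nearest point $\zeta$ of a $\kappa$-net changes $\eta_s(\theta)$ by at most $\kappa$ in $\mathbf E\,d$. Take $\mathbf G'$ as in (3.4) with $\varepsilon=\kappa$, and put $Z=\mathbf G'(\zeta)$. Then
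$$\mathbf E\,d\big(\operatorname{Law}(\zeta\mid\mathcal G_u),\operatorname{Law}(\zeta\mid\mathcal G_{u'})\big)\le2\kappa+|\varphi_Z(u)-\varphi_Z(u')|^{1/2}.$$
A bounded number of values of $u$ for each $\zeta$ therefore yields a $4\kappa$-net at $s$. The claim follows.

Now take a $\kappa$-net $\zeta_1,\dots,\zeta_R$ at $s^+$, and put $Z_k=\mathbf G(\zeta_k)$. Each $\mathbf G(\eta_{s^+}(\theta))$ is within $\sqrt{N\kappa}$ of some $Z_k$ in $L^2$. By (3.6), the integrand in the statement is at most
$$2N\kappa+2\sum_{k\le R}\big[\varphi_{Z_k}(u+\delta-\theta)-\varphi_{Z_k}(u-\theta)\big].$$
Its integral is at most $2N\kappa+2RN\delta$. Let $\delta\to0$ and then $\kappa\to0$. $\square$

**PROPOSITION 3.4.** *Let $q$ be 1-Lipschitz on $Y_{r^+}$ and convex on $K=K(r)$. Let $v:Y_r\to\mathbf R$ be convex. Suppose that $v\le q$ on $Y_{r^+}$ and that*
$$v(\mu)\le q(e)+d(e,\mu)\qquad\forall\mu\in Y_r,\ e\in K. \tag{3.7}$$
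*Then for each $\mu\in Y_r$ there is $G\in\mathcal A_r$ with $G\le q$ and $\langle G,\mu\rangle_r\ge v(\mu)$.*

PROOF. If $K=\varnothing$, take $G=q$. Otherwise, let $\mathcal L$ be the set of affine 1-Lipschitz functions $\ell$ on $K$ with $\inf q-1\le\ell\le q$. It is convex, and compact for pointwise convergence. Moreover, $\max_{\mathcal L}\ell=q$ on $K$. Indeed, $q|_K$ extends to a convex 1-Lipschitz function on the ambient seminormed space, and the supporting affine functions of this extension at points of $K$ restrict to elements of $\mathcal L$.

Let $\mathcal P$ be the set of finitely supported nonnegative measures $\Pi$ on $Y_{r^+}\times K$ whose first marginal $\mu_1$ satisfies $\mu_1\le\mu$. Put
$$\Psi(\ell,\Pi)=\int q\,d(\mu-\mu_1)+\int[\ell(e)+d(e,a)]\,\Pi(da,de).$$

Suppose that $\Pi$ has mass $p>0$. Let $\bar e\in K$ be the barycentre, in $Y_{r^+}$, of its normalized second marginal. Every $G\in\mathcal A_r$ is 1-Lipschitz and affine on $K$, so
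$$\int d(e,a)\,d\Pi\ge p\,d(\bar e,\mu_1/p).$$
Choose $\ell$ with $\ell(\bar e)=q(\bar e)$. By (3.7) and convexity,
$$\Psi(\ell,\Pi)\ge\int v\,d(\mu-\mu_1)+p\,v(\mu_1/p)\ge v(\mu).$$
For $p=0$, the bound $\Psi\ge v(\mu)$ is immediate.

By Lemma 1.2, one $\ell\in\mathcal L$ satisfies $\inf_\Pi\Psi(\ell,\Pi)\ge v(\mu)$. This infimum equals $\langle G,\mu\rangle_r$, where
$$G(a)=q(a)\wedge\inf_{e\in K}[\ell(e)+d(e,a)].$$
The function $G$ is 1-Lipschitz and equals $\ell$ on $K$, so it belongs to $\mathcal A_r$. $\square$

### 3.3. Separately convex kernels.

**PROPOSITION 3.5.** *The numbers $\delta_m$ can be chosen so that, for every $m$, there is a symmetric function $V_m$ on $Y^m\times Y^m$ with the following properties.*

(V1) *For each $b\in Y^m$, the function $V_m(\cdot,b)$ is convex on every $Y_r$, $r<T$.*

(V2) *$V_m(a,b)\le d(a,x)+d(x,b)$ for all $a,b\in Y^m$ and all $x\in Y^m$ of depth at most $m$.*

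(V3) *For every lottery $y$ and every interval $I\subseteq[0,1]$ of length $\tau$,*
$$\frac1{\tau^2}\iint_{I^2}V_m(f^m_y(\theta),f_y^m(\theta'))\,d\theta\,d\theta'\ge\frac12+2^{-m-2}-P(\xi\ge T-1).$$

PROOF. *Level 0.* For a label $l$, let $q_l$ be its indicator on $Y_T$. Extend it backwards by $q_l(\mu)=\langle q_l,\mu\rangle_r$. It is affine on each $Y_r$ and, by induction, 1-Lipschitz. Put
$$V_0(a,b)=1-\sum_lq_l(a)q_l(b).$$
Then (V1) is clear, and (V2) follows from
$$V_0(a,b)\le1-q_l(a)q_l(b)\le(1-q_l(a))+(1-q_l(b))\le d(a,l)+d(l,b).$$

We have $q_l(f^0_y(\theta))=P(\lfloor\theta+\xi\rfloor_0=l)$. Its average $\bar q_l$ over $I$ is at most $\delta_0/\tau=1/4$ for $l<T$, and at most $P(\xi\ge T-1)$ for $l=T$. Since $\sum_l\bar q_l^{\,2}\le\max_l\bar q_l$, (V3) holds.

*Definition of $V_{m+1}$.* Suppose that $\delta_0,\dots,\delta_m$ and $V_m$ are given. Put $\varepsilon=2^{-m-5}$, and take $\mathbf G:Y^m\to[0,1]^N$ as in (3.4). Below, $r$ denotes a point of $D_{m+1}\setminus\{T\}$, $s=\lfloor r\rfloor_m$, and $d=d_{m+1}$.

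For $\mu\in Y^{m+1}_r$, let $B_r(\mu)$ be the variance, under $\mu(da)$, of the vector $\langle\mathbf G,\pi a\rangle_s$ (the sum of the variances of its components). Extend $B_r$ backwards to the sets $Y_{r'}$, $r'<r$, by $B_r(\mu)=\langle B_r,\mu\rangle_{r'}$. Then $B_r\ge0$. It is affine on $Y_{r'}$ for $r'<r$, concave for $r'=r$, and zero for $r'>r$. Define
$$W(a,b)=V_m(\pi a,\pi b),\qquad V_{m+1}(a,b)=W(a,b)-3\varepsilon-\frac4{\varepsilon^3}\sum_rB_r(a)B_r(b).$$
By Proposition 3.1(ii), both functions satisfy (V1). Moreover, for $z$ of depth at most $m$,

$$V_{m+1}(a,b)\le W(a,b)\le d_m(\pi a,\pi z)+d(z,b)\le d(a,z)+d(z,b). \tag{3.8}$$

*Proof of* (V3). By (3.2) and (3.5), in the notation of Proposition 3.3,
$$B_r(f^{m+1}_y(\theta))=\mathbf E\big|M^{s,\theta}_{r^+-\theta}-M^{s,\theta}_{r-\theta}\big|^2.$$
Let $\bar B_r$ be the average of this quantity over $I$. Orthogonality of martingale increments gives $\sum_r\bar B_r\le N|D_m|$. By Proposition 3.3, $\max_r\bar B_r\to0$ as $\delta_{m+1}\to0$, uniformly in $y$ and $I$. Fix $\delta_{m+1}$ so small that $4\varepsilon^{-3}\sum_r\bar B_r^2\le\varepsilon$ for all $y$ and $I$. The total loss in (V3) is then at most $4\varepsilon=2^{-m-3}$, as required.

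*Proof of* (V2). By (3.8), we may assume that $x$ has depth $m+1$. Then $x\in K^{m+1}_r$ for some $r$.

First, let $a,b\in Y_r$. Let $Z$ be the set of points of $Y_{r^+}$ of depth at most $m$. It contains $K(r)$ and the atoms of $x$. Fix an atom $a_0$ of $a$, and define on $Y_{r^+}$
$$p(z)=d_m(\pi a_0,\pi z),\qquad q=\inf_{z\in Z}[p(z)+d(z,\cdot)].$$
The function $p$ is 1-Lipschitz and convex on $K(r)$, and $q=p$ on $Z$. By (3.8), Proposition 3.4 applies to $v=W(a_0,\cdot)$. It gives $G\in\mathcal A_r$ with $G\le q$ and $\langle G,b\rangle_r\ge W(a_0,b)$.

Put $G'=\sup_{z\in Z}[G(z)-d(z,\cdot)]$. This function is 1-Lipschitz and equals $G$ on $Z$, so $G'\in\mathcal A_r$. Since $G\le p$ on $Z$, we also have $G'\le p$ on $Y_{r^+}$. Hence
$$W(a_0,b)\le\langle G,b-x\rangle_r+\langle G',x-a\rangle_r+\langle G',a\rangle_r\le d(b,x)+d(x,a)+\langle p,a\rangle_r.$$
Now integrate with respect to $a(da_0)$. By (3.4),
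$$\iint d_m(\pi a_0,\pi a_1)\,a(da_0)\,a(da_1)\le2\varepsilon+\sqrt{2B_r(a)}.$$
Using the convexity of $W(\cdot,b)$ and then symmetry, we obtain
$$W(a,b)\le d(a,x)+d(x,b)+2\varepsilon+\sqrt{2B_r(a)}\wedge\sqrt{2B_r(b)}.$$
Since $t\le\varepsilon+t^4/\varepsilon^3$ for $t\ge0$, the last term is at most $\varepsilon+4\varepsilon^{-3}B_r(a)B_r(b)$. Therefore

$$V_{m+1}(a,b)\le d(a,x)+d(x,b)\qquad\forall a,b\in Y_r. \tag{3.9}$$

Second, we carry (3.9) backwards. Let $\rho<r$ be a grid point, so that $x\in Y_{\rho^+}$. Suppose that, for a fixed $b$, the inequality in (3.9) holds for all $a\in Y_{\rho^+}$. Apply Proposition 3.4 at $\rho$ with
$$q=d(x,\cdot),\qquad v=V_{m+1}(\cdot,b)-d(x,b).$$
Condition (3.7) follows from (3.8) and the triangle inequality, because the points of $K(\rho)$ have depth at most $m$. For $a\in Y_\rho$, we obtain $G\in\mathcal A_\rho$ with $G(x)\le0$ and
$$v(a)\le\langle G,a\rangle_\rho\le\langle G,a-x\rangle_\rho\le d(a,x).$$
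So the inequality holds for all $a\in Y_\rho$. Applying this to each variable in turn, we pass from $Y_{\rho^+}\times Y_{\rho^+}$ to $Y_\rho\times Y_\rho$. After finitely many steps we reach $Y_0$, which proves (V2). $\square$

PROOF OF LEMMA 3.1. Choose the grids by Proposition 3.5. On the finitely supported signed measures on $Y^m_{r^+}$, consider the seminorm
$$\sup\{|\langle G,\mu\rangle_r|:G\in\mathcal A_r,\ |G|\le1\}.$$
It induces $d_m$ on $Y_r^m$. Let $E_r^m$ be the associated Banach space, let $E^m$ be the $\ell^1$-sum over $r$ of the spaces $L^1([r,r^+);E_r^m)$, and let $E$ be the $\ell^\infty$-sum of the $E^m$. Put $\iota y=(f^m_y)_{m\ge0}$. Then
$$\|\iota y-\iota y'\|=\sup_m\int_0^Td_m(f^m_y(\theta),f^m_{y'}(\theta))\,d\theta.$$

Properties (i) and (ii) follow from (3.3), because $f_y^m(\theta)=T$ for $\theta\ge T$.

For (iii), take $\theta'=\theta+t$ in Proposition 3.2(ii). Its hypotheses fail only on a set of $\theta$ which does not depend on $m$, and whose measure tends to zero with $t$.

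For (iv), let $y$ have $n$ jump times and write $f=f_y^n$. By Proposition 3.2(i), we may take $x=f(\theta')$ in (V2). This gives
$$d_n(f(\theta),f(\theta'))\ge V_n(f(\theta),f(\theta')).$$
Divide $[0,1]$ into $1/\tau$ intervals $I$ of length $\tau$. By (V3) and (3.3),
$$\tau\Big(\frac12-P(\xi\ge T-1)\Big)\le\sum_I\iint_{I^2}d_n(f(\theta),f(\theta'))\,d\theta\,d\theta'\le2\int_0^\tau\|\iota\sigma_ty-\iota y\|\,dt.$$
This proves (iv). $\square$

**REMARK 3.1.** Several ingredients have earlier sources. Temporal lotteries are due to Kreps and Porteus [16]. Without the sets $K(r)$, (3.1) is a nested distance as in Pflug and Pichler [17]. Bravo and Cominetti [6] used recursive optimal transport to construct extremal nonexpansive maps. The shift in $\theta$ is Howland's device [13]. Proposition 3.4 is related to the convex Katětov functions of Ben Yaacov [4], and the use of separately convex kernels to Aumann and Hart [1].

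## 4. Semigroups without Lipschitz orbits.

**THEOREM 4.1** (Arbitrarily rough orbits). *Let $\omega:(0,\infty)\to(0,\infty)$ be nondecreasing, with $\omega(0+)=0$. There are a nonempty bounded closed convex set $Q\subseteq C[0,1]$ and a contraction semigroup $S$ on $Q$ such that*

$$\lim_{t\downarrow0}\frac1{\omega(t)}\sup_{u\le t}\|S(u)x-x\|=\infty\qquad\forall x\in Q. \tag{4.1}$$

PROOF. For $i\ge1$, put $T_i=i+1$ and $w_i=1/(iT_i)$. Choose $\tau_i\downarrow0$ with $1/\tau_i\in\mathbf N$ and $\omega(\tau_i)\le w_{i+1}/i$. Let $\iota_i:\mathcal T\to E_i$ be given by Lemma 3.1 for $(T_i,\tau_i)$.

Let $h_y\in L^1(\mathbf R)$ be the density of $\xi+U$, where $U$ is uniform on $[0,1]$ and independent of $\xi$. In the $\ell^\infty$-sum of $L^1(\mathbf R),E_1,E_2,\dots$, put
$$Jy=(h_y,\ w_1\iota_1y,\ w_2\iota_2y,\dots).$$
The set $J\mathcal T$ is bounded and stable under midpoints, so its closure $Q_0$ is convex.

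By Lemma 3.1(ii), the formula $S(t)Jy:=J\sigma_ty$ gives a well-defined semigroup of 1-Lipschitz maps, which extends to $Q_0$. Its orbits are continuous. This follows from Lemma 3.1(iii), the bound $\|w_i\iota_iy\|\le1/i$, and the continuity of translation in $L^1$.

Let $x=\lim_kJy_k\in Q_0$. The densities $h_{y_k}$ converge in $L^1$, so they are tight. Hence there is $i_0$ such that $P(\xi\ge i_0)\le1/4$ for every $y_k$. Apply Lemma 3.1(iv) and let $k\to\infty$. We obtain
$$\sup_{u\le\tau_i}\|S(u)x-x\|\ge w_i/8\qquad\forall i\ge i_0.$$
For $\tau_{i+1}\le t\le\tau_i$ and $i\ge i_0$, it follows that
$$\sup_{u\le t}\|S(u)x-x\|\ge w_{i+1}/8\ge i\,\omega(t)/8.$$
Thus (4.1) holds on $Q_0$.

Finally, take the smallest subset of $Q_0$ which contains a given point and is stable under midpoints and under $S(t)$ for rational $t$. It is countable, so its closure $Q$ is separable, convex and invariant. By the Banach–Mazur theorem, the closed span of $Q$ embeds linearly and isometrically in $C[0,1]$. $\square$

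For $x\in Q$ and $\lambda,h>0$, let $J_{\lambda,h}x$ be the unique solution $y\in Q$ of
$$y+\frac\lambda h\,(y-S(h)y)=x,$$
which exists by the contraction principle. The standard construction of a generator lets $h\to0$ in this equation.

**THEOREM 4.2.** *Let $S$ be given by Theorem 4.1 with $\omega(t)=1/\log(e+1/t)$. Then:*

(i) *no orbit is Lipschitz or Hölder continuous on any nondegenerate interval;*

(ii) *$\|S(t)x-x\|/t\to\infty$ as $t\downarrow0$, for every $x\in Q$;*

(iii) *$\mathcal V(S)=\varnothing$, so no accretive operator generates $S$;*

(iv) *there are no $x\in Q$, $\lambda>0$ and $h_k\downarrow0$ for which $J_{\lambda,h_k}x$ converges in norm.*

PROOF. For (i), apply (4.1) to the value of the orbit at the left end of the interval.

Suppose that $y_k\to y$, $h_k\downarrow0$ and $\|S(h_k)y_k-y_k\|\le ch_k$. Then $\|S(jh_k)y_k-y_k\|\le cjh_k$ for all $j$, so $\|S(t)y-y\|\le ct$ for all $t$. This contradicts (i). Taking $y_k=x$ proves (ii). Taking $y_k=J_{\lambda,h_k}x$ and $c=\operatorname{diam}(Q)/\lambda$ proves (iv).

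If $(y,v)\in\mathcal V(S)$, then (1.2) with $x=y$ gives $\|S(t)y-y\|\le t\|v\|$. This contradicts (ii), and Lemma 1.1 gives (iii). $\square$

**REMARK 4.1.** Part (iv) strengthens the counterexample of [9]. That example is finite dimensional, so its approximations still have convergent subsequences.

**REMARK 4.2.** Theorem 2.1 answers the generation problem negatively on a whole Banach space. Theorem 4.2 answers the question of Lipschitz orbits negatively on closed convex sets. We do not know whether a semigroup on a whole Banach space can have no Lipschitz orbit, or whether either phenomenon can occur in a reflexive space.
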